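\documentclass{amsart}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\mbI}{\mathbf{I}}
\newcommand{\mbT}{\mathbf{T}}
\newcommand{\mbY}{\mathbf{Y}}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcQ}{\mathcal{Q}}
\newcommand{\mcR}{\mathcal{R}}
\newcommand{\mcT}{\mathcal{T}}
\newcommand{\mcZ}{\mathcal{Z}}
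\newcommand{\sA}{\mathsf{A}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ad}{ad}

\title[Completeness of the Bethe ansatz]{Completeness of the Bethe ansatz for the Yangian of a simple Lie algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mfg$ be a complex simple Lie algebra. For each element $\kappa$ of a maximal torus, the universal $R$-matrix of the Yangian of $\mfg$ produces commuting transfer matrices. We prove that the Bethe ansatz for these operators is complete in every Dynkin type, for generic $\kappa$.

More precisely, let $V$ be a tensor product of fundamental modules in non-resonant position, for instance a homogeneous spin chain. We show that $V$ is the regular representation of the algebra generated by the transfer matrices. This algebra is the ring of functions on the scheme of Baxter polynomials for which the fundamental $q$-characters have no spurious poles. A local form of the theorem holds for every regular $\kappa$ and every irreducible module with rational highest weight. The proof realizes $V$ as the twisted trace space of a bimodule over the negative half of the Yangian, and shows that the universal scheme of Baxter polynomials is smooth.
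\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Let $\mfg$ be a complex simple Lie algebra with Yangian $Y$. Khoroshkin and Tolstoy \cite{KT96} studied the Yangian double in order to write Drinfeld's universal $R$-matrix $\mcR(s)$ \cite{Dr85} as a product of triangular factors. That programme has since been carried out. Wendlandt's formal shift operator \cite{W22} takes the canonical tensor of the double to $\mcR(s)$ \cite{WRQD}, and the factorization $\mcR=\mcR^+\mcR^0\mcR^-$ was constructed in \cite{GTLW}. Here we apply this factorization to the spectral problem for which $R$-matrices were introduced.

Let $\bT$ be a maximal torus of the simply connected group of $\mfg$, and fix a \emph{twist} $\kappa\in\bT$. For a $Y$-module $V$ and a finite-dimensional $Y$-module $W$, the transfer matrix is
\[
\mcT_W(s)=\tr_W\big(\kappa\,\mcR_{W,V}(s)\big)\in\End(V)[\![s^{-1}]\!].
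\]
As $W$ varies, the coefficients of these series generate a commutative algebra $\mcB_\kappa(V)$, the \emph{Bethe algebra}. Its elements are the conserved quantities of the XXX spin chain with space of states $V$. The Bethe ansatz predicts their eigenvalues. It is called \emph{complete} if it produces all the eigenvalues, with the right multiplicities, and nothing else.

\subsection{}
We recall the prediction for the Heisenberg chain, where $\mfg=\mathfrak{sl}_2$ and $V=(\C^2)^{\otimes n}$. Throughout, $\hbar=2$. Up to a scalar, the eigenvalues of $\mcT_{\C^2}(s)$ have the form
\[
\frac{Q(s-1)}{Q(s+1)}+\kappa^{-\alpha}\Big(\frac{s}{s+2}\Big)^{n}\frac{Q(s+3)}{Q(s+1)}
\]
for a monic polynomial $Q$. The transfer matrix has no pole at the zeros of $Q(s+1)$, so the apparent poles must cancel. This gives the Bethe equations for the roots of $Q$.

In higher rank the Bethe equations alone are not the right condition. For $\mathfrak{sl}_3$, once denominators are cleared, they are solved by $Q_1=(u-w)(u-w-2)$ and $Q_2=u-w-1$ for every $w\in\C$. The correct condition is the absence of poles in \emph{all} the fundamental transfer matrices.

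\subsection{}
Let $\{\alpha_i\}_{i\in\mbI}$ be the simple roots, $b_{ij}=(\alpha_i,\alpha_j)$ and $d_i=b_{ii}/2$. Let $V=L(\psi)$ be the irreducible module whose highest weight is a tuple $\psi=(\psi_i(u))$ of rational functions with $\psi_i(\infty)=1$. All finite-dimensional irreducible modules have this form. For $\beta=\sum\beta_i\alpha_i$, let $V_\beta$ be the weight space lying $\beta$ below the highest weight.

Let $Q=(Q_i)$ be a tuple of monic polynomials with $\deg Q_i=\beta_i$, and put
\begin{equation}\label{Xi}
\Xi_i(u)=\kappa^{\alpha_i}\psi_i(u)\prod_{j\in\mbI}\frac{Q_j(u-b_{ij})}{Q_j(u+b_{ij})}.
\end{equation}
The $q$-character of the $j$-th fundamental module $W_j$ has the form $\sY_{j,0}\,F_j(\sA_{i,a}^{-1})$. Here $F_j$ is a polynomial in variables indexed by $(i,a)\in\mbI\times\Z$, which is computed by the Frenkel--Mukhin algorithm. Define
\begin{equation}\label{tj}
t_j(s;Q)=\frac{Q_j(s-d_j)}{Q_j(s+d_j)}\,F_j\big(\Xi_i(s+a)^{-1}\big).
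\end{equation}
Call two complex numbers \emph{congruent} if they differ by an integer. Let $\Sigma$ be the set of numbers congruent to a zero or a pole of some $\psi_i$. The \emph{Baxter scheme} $Z_\beta$ parametrizes the tuples $Q$ which have no root in $\Sigma$ and for which no $t_j(s;Q)$ has a pole outside $\Sigma$. Its equations are written out in Section \ref{ssec:family}.

\subsection{}
We can now state our results. Recall that $\kappa$ is \emph{regular} if $\kappa^\alpha\neq1$ for every root $\alpha$.

\begin{theorem}\label{T:local}
Let $V=L(\psi)$ and let $\kappa$ be regular.
\begin{enumerate}[font=\upshape]
\item\label{local:1} There are monic polynomials $\mcQ_i(u)\in\End(V_\beta)[u]$ of degree $\beta_i$ whose coefficients generate the image of $\mcB_\kappa(V)$, such that $\mcT_{W_j}(s)$ is a scalar series times $t_j(s;\mcQ)$.
\item\label{local:2} Let $V_\beta^\circ$ be the sum of the generalized eigenspaces of $\mcQ$ whose eigenvalue has no root in $\Sigma$. Then $Z_\beta$ is a finite local complete intersection, and $V_\beta^\circ$ is a free $\mcO(Z_\beta)$-module of rank one.
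\end{enumerate}
\end{theorem}

We say that a statement holds for \emph{generic} $\kappa$ if it holds outside a locally finite union of hypersurfaces in the regular part of $\bT$. Let $W_i(a)$ be the fundamental module with spectral parameter $a$.

\begin{theorem}\label{T:main}
Let $V=W_{i_1}(a_1)\otimes\cdots\otimes W_{i_n}(a_n)$, where no difference $a_k-a_l$ is a nonzero integer. For generic $\kappa$, one has $V_\beta=V_\beta^\circ$ for all $\beta$. Consequently:
\begin{enumerate}[font=\upshape]
\item $\mcB_\kappa(V)\cong\prod_\beta\mcO(Z_\beta)$, and $V$ is its regular representation.
\item Every eigenspace of $\mcB_\kappa(V)$ is a line, and the eigenlines in $V_\beta$ are in bijection with the points of $Z_\beta$.
\item The number of points of $Z_\beta$, counted with multiplicity, is $\dim V_\beta$.
\end{enumerate}
\end{theorem}

The homogeneous chain $W_i^{\otimes n}$ is a special case. For chains of higher spin we have the following.

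\begin{theorem}\label{T:KR}
Let $V$ be a tensor power of a Kirillov--Reshetikhin module. For generic $\kappa$, the algebra $\mcB_\kappa(V)$ is a local complete intersection and $V$ is its regular representation. In particular, every eigenspace is a line.
\end{theorem}

Along the way we show, in all types, that every admissible solution of the Bethe equations is an eigenvalue; see Proposition \ref{P:adm}.

\subsection{}
The requirement that the $t_j$ be free of poles is Reshetikhin's analytic Bethe ansatz \cite{Re87}; see also \cite{KS95}. The form \eqref{tj} of the eigenvalues was conjectured in \cite{FR99}. For quantum affine algebras it was proved by Frenkel and Hernandez \cite{FH15}, and the Bethe equations were derived in \cite{FJMM17}. Part \eqref{local:1} of Theorem \ref{T:local} is the Yangian form of these results, and we claim no novelty for its statement.

Those results lead from eigenvectors to solutions. In the other direction, Bethe vectors have been constructed by nesting \cite{KR83}, from Drinfeld currents \cite{EKP07,LPR26}, and from quiver varieties in simply-laced type \cite{AO17}. In simply-laced type, the existence of a cyclic vector is also tied to Kirwan surjectivity \cite{MN18}.

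Completeness was proved for tensor products of vector representations of $\mathfrak{gl}_N$ by Mukhin, Tarasov and Varchenko \cite{MTV14}; see also \cite{CLV22}. For the Gaudin degeneration it is known in all types \cite{FFR10,Ry20}. For Yangians of other simply-laced types it has been studied conjecturally, in terms of $Q$-systems \cite{ESV20}. Lu \cite{Lu20} has conjectured that Bethe algebras of spin chains act cyclically through Frobenius algebras. Theorems \ref{T:main} and \ref{T:KR} confirm this for the chains they concern. To our knowledge, our description of the Bethe algebra is new in every type other than $\mathsf{A}$.

\subsection{}
The proof has two parts. First we identify $V$ with the quotient of the $Y^-$-bimodule $Y^-\otimes V$ by $\kappa$-twisted commutators. The idea of taking such a quotient is due to Feigin, Jimbo, Miwa and Mukhin \cite{FJMM15}, who used it to diagonalize the first Hamiltonian of quantum toroidal $\mathfrak{gl}_1$. We show that, on this quotient, the factors $\mcR^\pm$ drop out of every transfer matrix. When $\psi$ varies, the resulting modules form a Cohen--Macaulay sheaf on the universal Baxter scheme.

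Second, we prove that the universal Baxter scheme is smooth. The Baxter polynomials can be recovered from the $t_j$ by polynomial formulas, which come from the truncated $q$-characters of Hernandez and Leclerc \cite{HL16}. One can therefore deform a solution by deforming the germs of the $t_j$ freely. A Cohen--Macaulay sheaf with full support on a smooth space is locally free, and its rank can be read off at a general point.

\subsection{}
We do not describe the eigenvalues for which some $Q_i$ vanishes at a zero or pole of $\psi_i$. These can occur for special twists or other modules; for vector representations of $\mathfrak{gl}_N$ they are covered by \cite{MTV14}. We do not treat non-regular twists such as $\kappa=1$, and we do not claim that $Z_\beta$ is reduced.

\subsection{Outline}
Section \ref{sec:Y} collects the facts we need about $Y$. In Section \ref{sec:Bax} we construct the Baxter operators and prove the first part of Theorem \ref{T:local}. Section \ref{sec:Z} proves that the universal Baxter scheme is smooth. The remaining statements are proved in Section \ref{sec:Comp}.

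\section{Yangians, $R$-matrices and characters}\label{sec:Y}

\subsection{The Yangian}
We normalize the invariant form so that the $d_i$ are coprime positive integers. Let $Y$ be the Yangian with generators $x_{ir}^\pm,h_{ir}$ as in \cite[Def.~2.1]{W22}, with $\hbar=2$. Put $\xi_i(u)=1+2\sum_rh_{ir}u^{-r-1}$.

For $f=\sum f_rz^r\in\C[z]$, write $x_i^\pm(f)=\sum f_rx_{ir}^\pm$ and $x_i(f)=x_i^-(f)$. For a polynomial $F=\sum F_{rs}z^rw^s$, write $F\cdot x_i[z]x_j[w]$ for $\sum F_{rs}x^-_{ir}x^-_{js}$, and similarly for longer words. The defining relations give
\begin{gather}
\xi_j(u)\,x_i(f)\,\xi_j(u)^{-1}=x_i\Big(\frac{u-z-b_{ij}}{u-z+b_{ij}}\,f\Big),\label{R:hx}\\
[x_i^+(f),x_j(g)]=\tfrac12\,\delta_{ij}\Res(fg\xi_i),\label{R:xx}\\
(z-w+b_{ij})F\cdot x_i[z]x_j[w]=(z-w-b_{ij})F\cdot x_j[w]x_i[z],\label{R:quad}
\end{gather}
where $\Res$ is the coefficient of $u^{-1}$. If $b_{ij}=0$, then $x_i(f)$ and $x_j(g)$ commute.

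Let $Y^\pm$ and $Y^0$ be the subalgebras generated by the $x^\pm_{ir}$ and by the $h_{ir}$. Let $Y^\pm_\beta\subset Y^\pm$ be the subspace of weight $\pm\beta$, and let $Y^\pm_{>0}=\bigoplus_{\beta\neq0}Y^\pm_\beta$. Filter $Y$ by $\deg x^\pm_{ir}=\deg h_{ir}=r$. By the Poincar\'e--Birkhoff--Witt theorem \cite{Lev93}, $Y\cong Y^-\otimes Y^0\otimes Y^+$. The associated graded Hopf algebra of $Y$ is $U(\mfg[t])$, and that of the algebra $Y^-$ is $U(\mathfrak{n}^-[t])$.

\subsection{Loop weights}
Let $\mfp$ be the span of the coefficients of the series $\log\xi_i(u)$, so that $Y^0$ is the symmetric algebra of $\mfp$. Since $(b_{ij})$ is invertible, \eqref{R:hx} shows that $\mfp$ has a basis $\{p_{in}\}_{i\in\mbI,n\in\N}$ with
\[
[p_{in},x_j(f)]=\delta_{ij}\,x_i(z^nf).
\]
An \emph{$\ell$-weight} is a character $m$ of $Y^0$. We identify it with the tuple of series $m_i(u)=m(\xi_i(u))$. The $\ell$-weights form a group under multiplication, and evaluation on $\mfp$ is additive. For $a\in\C$, define $\ell$-weights by
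\[
(\sY_{i,a})_j=\Big(\frac{u-a+d_i}{u-a-d_i}\Big)^{\delta_{ij}},\qquad
(\sA_{i,a})_j=\frac{u-a+b_{ij}}{u-a-b_{ij}}.
\]
Then $\sA_{j,a}^{-1}(p_{in})=\delta_{ij}a^n$.

Let $\mcC_\beta$ be the affine space of tuples $Q$ of monic polynomials with $\deg Q_i=\beta_i$, and let $\mcO_\beta$ be its coordinate ring. A \emph{root} of $Q$ is a pair $(i,a)$ with $Q_i(a)=0$, counted with multiplicity. Let $\sA_Q$ be the product of the $\sA_{i,a}$ over the roots of $Q$. The space $Y^-_\beta$ is spanned by words with polynomial coefficients. It is therefore a finitely generated $\mcO_\beta$-module, on which $\ad p_{in}$ acts as the $n$-th power sum of the roots of $Q_i$.

Inequalities between complex numbers will always refer to congruent numbers. The $\ell$-weight $\sA_{i,a}$ equals $\sY_{i,a-d_i}\sY_{i,a+d_i}$ divided by a product of variables $\sY_{j,n}$ with $a-d_i<n<a+d_i$. This has the following consequence.
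\begin{enumerate}[label=(E)]
\item\label{E} Among the roots of $Q$ in a given congruence class, choose $(i,a)$ with $a+d_i$ maximal. Then $\sY_{i,a+d_i}$ has a positive exponent in $\sA_Q$, and no $\sY_{j,n}$ with $n>a+d_i$ occurs. The mirror statement holds when $a-d_i$ is minimal.
\end{enumerate}

\subsection{Highest weight modules}
Let $V$ be a highest weight module with highest $\ell$-weight $\psi$ and highest vector $v_+$. Then $V_\beta=Y^-_\beta v_+$ is a quotient $\mcO_\beta$-module of $Y^-_\beta$. Its generalized eigenspace at $Q$ is the $\ell$-weight space of $\ell$-weight $\psi\sA_Q^{-1}$. The next lemma is a variant of a result of \cite{MY14}.

\begin{lemma}\label{L:Verma}
Let $\psi_i=C_i/D_i$, where $C_i$ and $D_i$ are monic of the same degree. The quotient $\bV$ of the Verma module of highest weight $\psi$ by
\[
\sum_{i}Y^-x_i(D_i\C[z])v_+
\]
is a $Y$-module which surjects onto $L(\psi)$. Each $\bV_\beta$ is finite-dimensional. If $\beta\neq0$ and $Q$ lies in the support of $\bV_\beta$, then every root of $Q$ is congruent to a root of $\prod_iD_i$, and some $Q_i$ has a common root with $D_i$.
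\end{lemma}

\begin{proof}
By \eqref{R:hx} and \eqref{R:xx}, the vectors $x_i(D_if)v_+$ span a $Y^0$-stable space which is killed by $Y^+_{>0}$. This proves the first assertion.

Let $y$ be a word in $Y^-_\beta$ with letters $x_{j_1}[w_1],\dots,x_{j_n}[w_n]$. By \eqref{R:quad}, the letter $x_i[z]$ can be moved from the left of $y$ to its right once it has been multiplied by $\prod_k(z-w_k+b_{ij_k})$. Hence the map
\[
\C[z]\otimes\bV_\beta\to\bV_{\beta+\alpha_i},\qquad f\otimes v\mapsto x_i(f)v,
\]
kills the multiples of $D_i(z)\prod_k(z-w_k+b_{ij_k})$, which is monic in $z$. By induction on $\beta$, this gives finite-dimensionality and the congruence. The last assertion holds because $\bV_\beta$ is a quotient of $\bigoplus_iY^-_{\beta-\alpha_i}\otimes\C[z]/(D_i)$.
\end{proof}

\subsection{The coproduct and the universal $R$-matrix}
Put $\tilde h_i=h_{i1}-h_{i0}^2\in\mfp$, so that $[\tilde h_i,x_j(f)]=-b_{ij}x_j(zf)$. The coproduct is determined by the requirement that $\mfg\subset Y$ be primitive and by
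\begin{equation}\label{cop}
\Delta(\tilde h_i)=\tilde h_i\otimes1+1\otimes\tilde h_i-2\sum_{\alpha>0}(\alpha_i,\alpha)\,x_\alpha^-\otimes x_\alpha^+,
\end{equation}
where $(x_\alpha^+,x_\alpha^-)=1$. Let $\tau_s$ be the shift automorphism, and put $\Delta_s=(\tau_s\otimes1)\Delta$. By \cite[\S\S4, 6 and Thm.~7.4]{GTLW}, the universal $R$-matrix factors in $(Y\otimes Y)[\![s^{-1}]\!]$ as
\[
\mcR(s)=\mcR^+(s)\,\mcR^0(s)\,\mcR^-(s),
\]
and the following hold.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} $(1\otimes\Delta)\mcR(s)=\mcR_{13}(s)\mcR_{12}(s)$.
\item\label{R2} The coefficients of $\mcR^\pm(s)-1$ lie in $\bigoplus_{\gamma\neq0}Y^\pm_\gamma\otimes Y^\mp_\gamma$. For $p\in\mfp$,
\[
\mcR^-(s)\,\Delta_s(p)\,\mcR^-(s)^{-1}=\tau_s(p)\otimes1+1\otimes p.
\]
\item\label{R3} The coefficients of $\log\mcR^0(s)$ lie in $\mfp\otimes\mfp$. The resulting bimultiplicative pairing $\rho(m,m')=(m\otimes m')\mcR^0(s)$ of $\ell$-weights satisfies
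\[
\rho(m,\sA_{i,a}^{-1})=m_i(a-s),\qquad\rho(\sA_{i,a}^{-1},m)=m_i(a+s)^{-1}.
\]
\end{enumerate}
The last two formulas express the fact that $\mcR^0(s)$ intertwines the deformed Drinfeld coproduct and its opposite.

\begin{lemma}\label{L:cop}
For $p\in\mfp$ and $y\in Y^-$, one has
\[
\Delta(p)\in p\otimes1+1\otimes p+Y^-_{>0}\otimes Y^+_{>0},\qquad
\Delta(y)\in1\otimes y+Y^-_{>0}\otimes Y.
\]
\end{lemma}

\begin{proof}
The operator $\ad\mfp$ preserves $Y^\pm$. So \ref{R2} shows that the polynomial $\Delta_s(p)-\tau_s(p)\otimes1-1\otimes p$ has coefficients in $Y^-_{>0}\otimes Y^+_{>0}$. Setting $s=0$ gives the first claim. The second follows for $y=x^-_{ir}=[p_{ir},x^-_{i0}]$, and then for products.
\end{proof}

\subsection{$q$-characters}
A monomial in the $\sY_{i,a}^{\pm1}$ is \emph{dominant} if it has no negative exponent. The finite-dimensional irreducible modules are the $L(m)$ with $m$ dominant. The fundamental modules are $W_i(a)=L(\sY_{i,a})$, and $W_i=W_i(0)$.

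The $q$-character $\chi_q(W)$ of a finite-dimensional module is the sum of its $\ell$-weights, counted with multiplicity. It is multiplicative on tensor products \cite{Kn95}. The following facts are due to Frenkel and Mukhin \cite[\S\S4--6]{FM01}. They apply to $Y$ by the comparison of $q$-characters in \cite{GTL16}. Let $\ell$ be the product of the lacing number and the dual Coxeter number of $\mfg$.
\begin{enumerate}[label=(Q\arabic*)]
\item\label{Q1} One has $\chi_q(W_i(a))=\sY_{i,a}+G$, where $G$ involves only the $\sY_{j,n}$ with $a<n\leq a+\ell$. The polynomial $G$ contains $\sY_{i,a}\sA_{i,a+d_i}^{-1}$ and contains no dominant monomial. Its monomial of lowest weight has the form $\sY_{j,a+\ell}^{-1}$.
\item\label{Q2} For each $i$, every $q$-character is a polynomial in the $\sY_{j,n}^{\pm1}$ with $j\neq i$ and the elements $\sY_{i,n}(1+\sA_{i,n+d_i}^{-1})$.
\end{enumerate}

The \emph{Kirillov--Reshetikhin module} with endpoints $z_-\leq z_+$ is $L(m)$, where
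\[
m=\sY_{i,z_-}\sY_{i,z_-+2d_i}\cdots\sY_{i,z_+}.
\]
Here $m_i(u)=(u-z_-+d_i)/(u-z_+-d_i)$, and the other components of $m$ are $1$.

\begin{lemma}\label{L:KR}
Every monomial of this module other than $m$ has the form $m\sA_Q^{-1}$ with $Q_i(z_++d_i)=0$. A tensor product of Kirillov--Reshetikhin modules is irreducible if any two factors have either equal or incongruent endpoints.
\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{L:Verma}. By \ref{E}, every monomial of the tensor product except the highest one then has a negative exponent. So there is only one composition factor.
\end{proof}

\section{Baxter operators}\label{sec:Bax}

In this section, $V$ is a quotient of the module $\bV$ of Lemma \ref{L:Verma}, with highest weight $\psi_i=C_i/D_i$.

\subsection{The bimodule $N$}
Let $M$ be the Verma module with trivial highest weight. We identify it with $Y^-$, so that $Y^-$ acts by left multiplication and $\mfp$ by commutators. Consider the $Y$-module
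\[
N=M\otimes V,\qquad N_\beta=\bigoplus_\gamma Y^-_{\beta-\gamma}\otimes V_\gamma,
\]
and put $\one=1\otimes v_+$. We also let $Y^-$ act on $N$ from the right, by $(m\otimes v)\cdot y=my\otimes v$.

\begin{lemma}\label{L:bimod}
The space $N$ is a $Y^-$-bimodule generated by $\one$. Each $N_\beta$ is a finitely generated $\mcO_\beta$-module, on which $p_{in}-\psi(p_{in})$ acts as the $n$-th power sum of the roots of $Q_i$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:cop}, $\Delta(Y^-)\subset Y^-\otimes Y$, so the two actions commute. For $y\in Y^-_\gamma$, the vector $y\cdot\one\cdot m$ equals $m\otimes yv_+$ plus terms whose second factor has higher weight. By induction on $\gamma$, the vector $\one$ generates $N$.

The same lemma gives $p\cdot\one=\psi(p)\one$, together with
\[
p\cdot(n\cdot y)=(p\cdot n)\cdot y+n\cdot[p,y].
\]
Hence the surjection $\bigoplus_\gamma Y^-_\gamma\otimes Y^-_{\beta-\gamma}\to N_\beta$ takes $\ad p$ to $p-\psi(p)$.
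\end{proof}

\subsection{Twisted traces}
Put $\kappa_i=\kappa^{\alpha_i}$. Let $H=H(V,\kappa)$ be the quotient of $N$ by the span of the twisted commutators
\[
n\cdot y-\kappa^\gamma\,y\cdot n\qquad(n\in N,\ y\in Y^-_\gamma).
\]
This span is stable under $Y^0$, so $H_\beta$ is an $\mcO_\beta$-module. The definition also makes sense over the ring
\[
R=\C[\kappa_i]_{i\in\mbI}\big[(1-\kappa^\alpha)^{-1}\big]_{\alpha>0},
\]
and we write $H_R$ for the result.

\begin{proposition}\label{P:trace}
The map $V\otimes R\to H_R$ given by $v\mapsto1\otimes v$ is an isomorphism. In particular, $V\cong H(V,\kappa)$ for every regular $\kappa$.
\end{proposition}

\begin{proof}
\emph{Surjectivity.} Choose root vectors $x_{\alpha,r}\in Y^-_\alpha$ of degree $r$ which lift a basis of $\mathfrak{n}^-[t]$. Order the ordered monomials in these vectors first by degree and then by length. Let $m=m'x$ be such a monomial, with $x=x_{\alpha,r}$.

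The element $\Delta(x)-x\otimes1-1\otimes x$ lies in $Y^-\otimes Y$ and has degree less than $r$. Also, $xm'-m'x$ is a combination of monomials smaller than $m$. Therefore
\[
(m'\otimes v)\cdot x-\kappa^\alpha\,x\cdot(m'\otimes v)=(1-\kappa^\alpha)\,m\otimes v+\cdots,
\]
where the omitted terms involve only smaller monomials. Surjectivity follows by induction.

\emph{Injectivity.} We work with formal power series in the $\kappa_i$, and let $\mfm$ be the ideal they generate. Write $v$ for $1\otimes v$, and write $|y|=\gamma$ for $y\in Y^-_\gamma$. Define an operator $\Theta$ on $N[\![\kappa]\!]$ by
\[
\Theta(v\cdot m)=\kappa^{|m|}\,m\cdot v.
\]
It is the identity on $V$, and it maps $Y^-_{>0}\otimes V$ into $\mfm N[\![\kappa]\!]$. So $\pi=\lim_k\Theta^k$ exists. It is a projection onto $V[\![\kappa]\!]$ and satisfies $\pi\Theta=\pi$.

Put $\delta(n,y)=\pi(n\cdot y)-\kappa^{|y|}\pi(y\cdot n)$. Then $\delta(v,m)=0$ and $\delta(n,1)=0$. Moreover,
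\[
\delta(n,my)=\delta(n\cdot m,y)+\kappa^{|y|}\delta(y\cdot n,m).
\]
Taking $n=v$ gives $\delta(v\cdot m,y)=-\kappa^{|y|}\delta(y\cdot v,m)$. So if all values of $\delta$ lie in $\mfm^kV[\![\kappa]\!]$, they lie in $\mfm^{k+1}V[\![\kappa]\!]$. Hence $\delta=0$. Thus $\pi$ induces a map $H_R\to V[\![\kappa]\!]$, and its composite with the map of the statement is the inclusion.
\end{proof}

We transport the $\mcO_\beta$-module structure of $H_\beta$ to $V_\beta$. The \emph{Baxter operators} $\mcQ_i(u)\in\End(V_\beta)[u]$ are the images of the tautological polynomials $Q_i(u)\in\mcO_\beta[u]$. Their matrix entries have coefficients in $R$.

When all the $\kappa_i$ are $0$, we have $H=N/N\cdot Y^-_{>0}$. By Lemma \ref{L:cop}, we then recover the original $\mcO_\beta$-module $V_\beta$.

\subsection{Transfer matrices}

\begin{theorem}\label{T:transfer}
Let $\kappa$ be regular and let $W$ be a finite-dimensional $Y$-module. On $V_\beta$,
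\begin{equation}\label{TQ}
\mcT_W(s)=\sum_m\dim(W_m)\,\kappa^{\wt m}\,\rho\big(m,\psi\sA_{\mcQ}^{-1}\big),
\end{equation}
where $m$ runs over the $\ell$-weights of $W$. In particular,
\[
\mcT_{W_j}(s)=\kappa^{\omega_j}\,\rho(\sY_{j,0},\psi)\,t_j(s;\mcQ),
\]
where $\omega_j$ is the $j$-th fundamental weight.
\end{theorem}

\begin{proof}
Apply \ref{R1} to a vector $1\otimes v\in N$. Since $Y^+_{>0}$ and $\mfp$ kill $1\in M$, the operator $\mcR_{W,M}$ acts on this vector as $\mcR^+_{W,M}$. So in $\End(W)\otimes N[\![s^{-1}]\!]$ we have
\begin{equation}\label{key}
\mcR^0_{W,N}\,\mcR^-_{W,N}\,(1\otimes v)=(\mcR^+_{W,N})^{-1}\,\mcR_{W,V}\,\mcR^+_{W,M}\,(1\otimes v).
\end{equation}
We apply $\tr_W(\kappa\,\cdot)$ to both sides.

The operator $\mcR^--1$ lowers weights in $W$, while $\mcR^0$ preserves them. So the left side becomes $\tr_W(\kappa\mcR^0_{W,N})(1\otimes v)$. In $H_\beta$, this is the right side of \eqref{TQ} applied to $v$.

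For the right side of \eqref{key}, write
\[
\mcR^+=\sum a\otimes y,\qquad(\mcR^+)^{-1}=\sum a'\otimes y',\qquad\mcR=\sum b\otimes c,
\]
with homogeneous terms. If $y'\in Y^-_\gamma$, then $a'$ has weight $\gamma$. Hence $\kappa a'=\kappa^\gamma a'\kappa$ on $W$, while $\kappa^\gamma y'\cdot n=n\cdot y'$ in $H$. In $H$ we therefore have
\[
\sum\tr_W(\kappa a'ba)\;y'\cdot(y\otimes cv)=\sum\tr_W(\kappa b\,aa')\;yy'\otimes cv.
\]
Since $\sum aa'\otimes yy'=1$, this equals $1\otimes\mcT_W(s)v$, which proves \eqref{TQ}. The last formula follows from \ref{R3}.
\end{proof}

\begin{corollary}\label{C:gen}
For regular $\kappa$, the Bethe algebra $\mcB_\kappa(V)$ is generated by the power sums $\mathbf{p}_{in}$, $n\geq0$, of the roots of the $\mcQ_i(u)$.
\end{corollary}

\begin{proof}
By \eqref{TQ}, $\mcB_\kappa(V)$ is contained in the algebra generated by the $\mathbf{p}_{in}$. Conversely, $\log m_i(u)=2(\wt m,\alpha_i)u^{-1}+O(u^{-2})$. By \ref{R3}, the coefficient of $s^{-n-1}$ in $\mcT_{W_j}(s)$ is therefore
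\[
-2\sum_i\Big(\sum_m\dim(W_j)_m\,(\wt m,\alpha_i)\,\kappa^{\wt m}\Big)\mathbf{p}_{in}
\]
plus a polynomial in the $\mathbf{p}_{ik}$ with $k<n$. The matrix in parentheses is the Jacobian of the characters of the $W_j$ at $\kappa$. These characters freely generate the ring of Weyl group invariants on $\bT$, so the Jacobian is invertible at regular points \cite[\S8]{St65}. We conclude by induction on $n$.
\end{proof}

This proves Part \eqref{local:1} of Theorem \ref{T:local}.

\subsection{Poles}

\begin{proposition}\label{P:poles}
Let $\kappa$ be regular, and let $\Sigma'$ be the set of numbers congruent to a root of $\prod_iC_iD_i$. The operator-valued rational function $t_j(s;\mcQ)$ has no pole outside $\Sigma'$.
\end{proposition}

\begin{proof}
By the definition of the transfer matrix,
\[
\kappa^{\omega_j}t_j(s;\mcQ)=\sum_\mu\kappa^\mu X_\mu(s),
\]
where $\mu$ runs over the weights of $W_j$ and the series $X_\mu(s)$ do not depend on $\kappa$.

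Fix $\epsilon>0$. When the $\kappa_i$ vanish, the roots of $\det\mcQ_i(u)$ lie in $\Sigma'$, by Lemma \ref{L:Verma}. So when the $\kappa_i$ are small enough, all poles of $t_j(s;\mcQ)$ lie within $\epsilon$ of $\Sigma'$. The characters $\kappa^\mu$ are linearly independent on the set of such $\kappa$. Hence each $X_\mu(s)$ is rational, with poles within $\epsilon$ of $\Sigma'$. Since $\epsilon$ is arbitrary and $\Sigma'$ is closed, the poles of $X_\mu(s)$ lie in $\Sigma'$.
\end{proof}

\subsection{Localization and Bethe vectors}
We regard $\mcO_{\beta-\alpha_i}[z]$ as an $\mcO_\beta$-algebra by adjoining the root $z$ to $Q_i$. Let $\mcC_\beta^D\subset\mcC_\beta$ be the open set on which $Q_i$ is coprime to $D_i$ for all $i$.

\begin{proposition}\label{P:loc}
Over $\mcC^D_\beta$, the module $H_\beta$ is the cokernel of
\[
\partial_\psi:\bigoplus_iY^-_{\beta-\alpha_i}\otimes\C[z]\to Y^-_\beta,\qquad
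m\otimes f\mapsto m\,x_i(f)-\kappa_i\,x_i(\psi_if)\,m.
\]
In particular, it depends only on $\psi$ and $\kappa$, and not on $V$.
\end{proposition}

\begin{proof}
Let $[\,\cdot\,]_+$ denote the polynomial part at infinity. We claim that
\begin{equation}\label{rank1}
x_i(f)\cdot\one=x_i\big([f\psi_i]_+\big)\otimes v_++1\otimes x_i(f)v_+.
\end{equation}
This is clear for $f=1$. Applying $-b_{ii}^{-1}(\tilde h_i-\psi(\tilde h_i))$ replaces $f$ by $zf$ on the left. By \eqref{cop} and \eqref{R:xx}, it does the same in the last term, and it replaces $[f\psi_i]_+$ by $z[f\psi_i]_++\Res(f\psi_i)=[zf\psi_i]_+$. This proves \eqref{rank1}. In particular,
\begin{equation}\label{exch}
x_i(D_if)\cdot\one=\one\cdot x_i(C_if).
\end{equation}

By Lemma \ref{L:cop}, $N_\beta$ has a filtration by $\mcO_\beta$-submodules with graded pieces $Y^-_{\beta-\gamma}\otimes V_\gamma$. By Lemma \ref{L:Verma}, the pieces with $\gamma\neq0$ vanish over $\mcC_\beta^D$. So there we have $N_\beta=\one\cdot Y^-_\beta$.

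A twisted commutator with a product $yy'$ is a sum of twisted commutators with $y$ and with $y'$. Hence $H_\beta$ is the cokernel of the $\mcO_\beta$-linear map
\[
\bigoplus_iN_{\beta-\alpha_i}\otimes\C[z]\to N_\beta,\qquad n\otimes f\mapsto n\cdot x_i(f)-\kappa_i\,x_i(f)\cdot n.
\]
Over $\mcC^D_\beta$, the polynomial $D_i(z)$ is invertible on the $i$-th summand. By \eqref{exch}, the map is then $\partial_\psi$.
\end{proof}

Call $Q$ \emph{admissible} if each $Q_i$ has simple roots, and if $w-w'\neq\pm b_{ij}$ for any two roots $(i,w)$, $(j,w')$ with $b_{ij}\neq0$. Call $Q$ \emph{separated} if its $\sum_i\beta_i$ roots are pairwise incongruent. A separated tuple is admissible.

\begin{proposition}\label{P:adm}
Let $Q\in\mcC^D_\beta$ be admissible. The fiber of $H_\beta$ at $Q$ is one-dimensional if the Bethe equations
\begin{equation}\label{Bethe}
\Xi_i(w)=-1\quad\text{for every root }(i,w)\text{ of }Q
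\end{equation}
hold, and it is zero otherwise. Thus, for regular $\kappa$, the tuple $Q$ is an eigenvalue of $\mcQ$ if and only if it satisfies \eqref{Bethe}.
\end{proposition}

\begin{proof}
The fiber of $Y^-_\beta$ at $Q$ is spanned by one word for each ordering of the roots of $Q$. By \eqref{R:quad}, these words are nonzero multiples of one another. So the fiber has dimension at most one.

It is nonzero for every $Q$. Indeed, supports are closed, so we may assume that $Q$ is separated. The tensor product of the modules $W_i(w-d_i)$ over the roots $(i,w)$ is irreducible by Lemma \ref{L:KR}. By \ref{Q1}, its weight space of depth $\beta$ has $Q$ in its support. This weight space is a quotient of $Y^-_\beta$.

The fiber of $H_\beta$ is obtained by imposing one relation for each root $(i,w)$. By Proposition \ref{P:loc} and \eqref{R:quad}, this relation is a generator multiplied by
\[
1-\kappa_i\psi_i(w)\prod_{(j,w')\neq(i,w)}\frac{w-w'-b_{ij}}{w-w'+b_{ij}}=1+\Xi_i(w),
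\]
where factors with $b_{ij}=0$ are omitted.
\end{proof}

When \eqref{Bethe} holds, the projection of $V_\beta$ onto this fiber is the Bethe covector attached to $Q$. It is nonzero by construction.

\section{The universal Baxter scheme}\label{sec:Z}

\subsection{Truncated characters}
Fix $L\in\N$ and put $\Omega=\mbI\times\{-L,\dots,L\}$. For $k=(i,p)$, write $k^+=(i,p+2d_i)$. The \emph{truncation} of a $q$-character is obtained by deleting the monomials which involve some $\sY_{j,n}$ with $n>L$. For $k=(i,p)\in\Omega$, let $T_k$ be the truncation of $\chi_q(W_i(p))$, and put
\[
\zeta_k=\sY_k\,\sY_{k^+}\,\sY_{k^{++}}\cdots,
\]
where the product stops on leaving $\Omega$. We set $\zeta_k=1$ for $k\notin\Omega$.

By \ref{Q1}, $T_k=\sY_k+G_k$, where $G_k$ involves only variables $\sY_{j,n}$ with $p<n\leq L$. So the $T_k$ are algebraically independent. For each $p$, the $T_{j,n}$ with $n>p$ generate the same field as the $\sY_{j,n}$ with $n>p$. Let $\mcK=\C[T_k]_{k\in\Omega}$. The following lemma is in the spirit of the cluster structure found in \cite{HL16}.

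\begin{lemma}\label{L:zeta}
The $\zeta_k$, $k\in\Omega$, are pairwise non-proportional irreducible elements of the polynomial ring $\mcK$.
\end{lemma}

\begin{proof}
Let $m$ be a dominant monomial in the $\sY_k$, $k\in\Omega$, and consider the corresponding product of fundamental $q$-characters. Its monomials have the form $m\sA_Q^{-1}$, and none involves a variable $\sY_{j,n}$ with $n<-L$.

By \ref{E}, the monomial $m\sA_Q^{-1}$ is deleted by truncation exactly when $Q$ has a root $(i,a)$ with $a+d_i>L$. In that case it is not dominant. This has two consequences. First, truncation commutes with such products. Second, every composition factor of the corresponding tensor product is some $L(m')$ with $m'$ a dominant monomial in the $\sY_k$, $k\in\Omega$. The factor $L(m)$ occurs once, and the others have lower weight. By induction on the weight, the truncation of $\chi_q(L(m))$ lies in $\mcK$.

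By Lemma \ref{L:KR}, the truncation of $\chi_q(L(\zeta_k))$ is $\zeta_k$. Hence $\zeta_k\in\mcK$.

We prove irreducibility by descending induction on $p$, where $k=(i,p)$. We have
\[
\zeta_k=\zeta_{k^+}T_k-\zeta_{k^+}G_k,
\]
and both $\zeta_{k^+}$ and $\zeta_{k^+}G_k$ are polynomials in the $T_{j,n}$ with $n>p$. So $\zeta_k$ is irreducible unless $k^+\in\Omega$ and $G_k\in\mcK$.

Suppose that $k^+\in\Omega$. By \ref{Q1}, $G_k$ is nonzero and contains no dominant monomial. On the other hand, every nonzero element of $\mcK$ contains a dominant monomial, as one sees by taking a term $\prod T_l^{n_l}$ of maximal weight. So $G_k\notin\mcK$.
\end{proof}

\subsection{The family}\label{ssec:family}
Fix a regular $\kappa$, a rational highest weight $\psi$, and a tuple $Q^0\in\mcC_\beta$ with no root in $\Sigma$. Choose a monic polynomial $D$ which is divisible by the denominators of the $\psi_i$ and has no root congruent to a root of $Q^0$. We will take $\deg D$ to be large.

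Let $B$ be the affine space of tuples $c=(C_i)$ of monic polynomials of degree $\deg D$, and put $\psi^c_i=C_i/D$. Then $\psi=\psi^{c^0}$ for a point $c^0\in B$. Define $t_j(s;c,Q)$ by \eqref{tj}, with $\psi^c$ in place of $\psi$. Clearing denominators, we write
\[
t_j=\frac{n_j(s)}{q_j(s)\,e_j(s)},\qquad n_j\in(\mcO(B)\otimes\mcO_\beta)[s].
\]
Here $q_j$ is a product of integer translates of the $Q_i$, and $e_j$ is a product of integer translates of $D$ and the $C_i$.

Consider the analytic open subset of $B\times\mcC_\beta$ on which no root of $Q$ is congruent to a root of $D\prod_iC_i$. The \emph{universal Baxter scheme} $\mcZ$ is its closed analytic subspace defined by the vanishing of the remainders of $n_j$ modulo $q_j$, for $j\in\mbI$. This does not depend on how the denominators are cleared. The same equations for the fixed $\psi$ define $Z_\beta$. Near $Q^0$, it is the fiber of $\mcZ$ over $c^0$.

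\begin{lemma}\label{L:sep}
If $(c,Q)\in\mcZ$ and $Q$ is separated, then the Bethe equations \eqref{Bethe} hold.
\end{lemma}

\begin{proof}
Let $(j,w)$ be a root of $Q$. By \ref{R3}, a monomial $m$ of $W_j$ contributes to $t_j$ the function obtained by substituting
\[
\sY_{i,n}\mapsto Q_i(s+n-d_i)/Q_i(s+n+d_i),
\]
multiplied by a function which is regular and nonzero at $s=w-d_j$. Since $Q$ is separated, the only factor which vanishes at this point is $Q_j(s+d_j)$. Its exponent is that of $\sY_{j,2d_j}$ in $m$ minus that of $\sY_{j,0}$.

By \ref{Q1}, the difference $\chi_q(W_j)-\sY_{j,0}(1+\sA^{-1}_{j,d_j})$ involves no $\sY_{j,n}$ with $n\leq0$. So its expression in the generators of \ref{Q2} involves $\sY_{j,n}(1+\sA^{-1}_{j,n+d_j})$ only for $n>0$. In each of its monomials, $\sY_{j,0}$ is therefore absent and $\sY_{j,2d_j}$ has a non-negative exponent. Thus the residue of $t_j$ at $s=w-d_j$ is a nonzero multiple of $1+\Xi_j(w)^{-1}$.
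\end{proof}

\subsection{Smoothness}

\begin{theorem}\label{T:smooth}
Suppose that $(c^0,Q^0)\in\mcZ$ and that $\deg D$ exceeds a bound depending only on $Q^0$. Then $\mcZ$ is smooth at $(c^0,Q^0)$. Every neighborhood of this point in $\mcZ$ contains a point $(c,Q)$ with $Q$ separated.
\end{theorem}

\begin{proof}
Let $A$ be a complete local Noetherian $\C$-algebra with residue field $\C$. By an \emph{$A$-point} we mean an $A$-valued point $(c,Q)$ of $B\times\mcC_\beta$ which reduces to $(c^0,Q^0)$. It lies in $\mcZ$ if and only if $t_j(z+x)\in A[\![x]\!]$ for all $j$ and all $z$ congruent to a root of $Q^0$.

\smallskip
\noindent\emph{Step 1: a criterion.} Choose a representative $z$ of each congruence class which contains a root of $Q^0$. All constructions below are made for each $z$ separately, except for the choice of $c'$ in Step 2. Choose $L_0$ so that the roots of $Q^0$ in the class of $z$ lie between $z-L_0$ and $z+L_0$. Define $\Omega$ using $L=L_0+\ell+3$, and recall that $d_i\leq3$. Call $(i,a)$ \emph{inner} if both $(i,a\pm d_i)$ lie in $\Omega$.

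Let $(c,Q)$ be an $A$-point. For $k=(i,p)\in\Omega$, let $\mathbf{q}_k\in A[x]$ be the Weierstrass polynomial of $Q_i(z+p-d_i+x)$, and put $\Pi=\prod_k\mathbf{q}_k$. Given units $g_k\in A[\![x]\!]^\times$, put
\begin{equation}\label{bfY}
\mbY_k=g_k\,\frac{Q_i(z+p-d_i+x)}{Q_i(z+p+d_i+x)}\in A[\![x]\!][\Pi^{-1}].
\end{equation}
We evaluate Laurent polynomials in the $\sY_k$ at $\mbY$ and at $g=(g_k)$. For inner $(i,a)$,
\[
\sA_{i,a}(\mbY)=\sA_{i,a}(g)\prod_j\frac{Q_j(z+a+x-b_{ij})}{Q_j(z+a+x+b_{ij})}.
\]
Fix $e\in\N$, depending only on $\mfg$, such that $\Pi^e\,m(\mbY)\in A[\![x]\!]$ for every monomial $m$ of every $T_k$. Say that $g$ is \emph{adapted} to $(c,Q)$ if
\begin{equation}\label{adapt}
\sA_{i,a}(g)\equiv\kappa_i\,\psi^c_i(z+a+x)\pmod{\Pi^e}\quad\text{for all inner }(i,a).
\end{equation}
We claim that, if $g$ is adapted for each $z$, then
\begin{equation}\label{crit}
(c,Q)\in\mcZ\iff T_k(\mbY)\in A[\![x]\!]\ \text{ for all }k\in\Omega\text{ and all }z.
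\end{equation}

Let $k=(j,p)$ with $-L\leq p\leq L-\ell$. Then $T_k$ is the full $q$-character of $W_j(p)$. By \eqref{tj} and \eqref{adapt}, the difference $T_k(\mbY)-g_k\,t_j(z+p+x)$ lies in $A[\![x]\!]$. For every other $p\in\Z$, \ref{Q1} and the choice of $L$ show that each monomial contributes a unit to $t_j(z+p+x)$. The same holds for $T_k(\mbY)$ when $p>L-\ell$. This proves \eqref{crit}.

\smallskip
\noindent\emph{Step 2: lifting.} Let $A'\to A$ be a surjection with kernel $J$, and let $(c,Q)$ be an $A$-point of $\mcZ$. Choose $g$ so that \eqref{adapt} is an equality. This is possible by descending recursion, because $\sA_{i,a}$ is $\sY_{i,a-d_i}$ times a monomial in variables with larger second index. By \eqref{crit}, the series $\mbT_k=T_k(\mbY)$ lie in $A[\![x]\!]$. Choose \emph{arbitrary} lifts $\mbT'_k\in A'[\![x]\!]$.

By Lemma \ref{L:zeta}, $\zeta_k$ is a polynomial in the $T_l$, so we may form $\zeta'_k=\zeta_k(\mbT')\in A'[\![x]\!]$. It lifts $\zeta_k(\mbY)$. The product defining $\zeta_k(\mbY)$ telescopes, so this series is a unit times $\mathbf{q}_k$. By the Weierstrass preparation theorem, $\zeta_k'$ is a unit times a Weierstrass polynomial $\mathbf{q}'_k$ which lifts $\mathbf{q}_k$. Put $\Pi'=\prod_k\mathbf{q}_k'$, and define a lift $Q'$ of $Q$ by
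\[
Q'_i(u)=\prod_z\prod_{p=-L}^{L}\mathbf{q}'_{i,p}(u-z-p+d_i).
\]
Put $\mbY'_k=\zeta'_k/\zeta'_{k^+}$. These series have the form \eqref{bfY} for $Q'$ and for units $g'_k$ lifting $g_k$.

Each $T_k$ is a Laurent polynomial in the $\zeta_l$, and this is an identity in $\mcK[\zeta_l^{-1}]_{l\in\Omega}$. Evaluating it at $\mbT'$ gives
\[
T_k(\mbY')=\mbT'_k\in A'[\![x]\!].
\]

It remains to choose a lift $c'$ of $c$ such that $g'$ is adapted to $(c',Q')$. Any lift satisfies \eqref{adapt} modulo $J$. For fixed $i$, the conditions \eqref{adapt} prescribe $C'_i(u)$ modulo the monic polynomials $\Pi'(u-z-a)^e$. These are pairwise comaximal, and the sum of their degrees is bounded in terms of $Q^0$. If $\deg D$ exceeds this bound, the Chinese remainder theorem provides a correction with coefficients in $J$ and of degree less than $\deg D$.

By \eqref{crit}, $(c',Q')$ is then an $A'$-point of $\mcZ$ lifting $(c,Q)$. Taking $A$ and $A'$ to be Artinian, we conclude that $\mcZ$ is smooth at $(c^0,Q^0)$.

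\smallskip
\noindent\emph{Step 3: separated points.} Apply Step 2 with
\[
A=\C,\qquad A'=\C[\![\epsilon_k]\!]_{k\in\Omega},\qquad\mbT'_k=\mbT_k+\epsilon_k.
\]
Then $\Pi'$ is a unit times $F(\mbT(x)+\epsilon)$, where $F=\prod_k\zeta_k\in\mcK$. By Lemma \ref{L:zeta}, $F$ is squarefree. Hence $F(\mbT(0)+\epsilon)$ is squarefree in $A'[\![x]\!]$. The substitution $\epsilon\mapsto\epsilon+\mbT(x)-\mbT(0)$ is an automorphism of $A'[\![x]\!]$, so $\Pi'$ is squarefree as well. Its discriminant is therefore nonzero.

It follows that the product over $z$ of the discriminants of $\Pi$ is a nonzero analytic function on the germ of $\mcZ$. At a nearby point where this function does not vanish, $Q$ is separated.
\end{proof}

\section{Completeness}\label{sec:Comp}

\subsection{Proof of Theorem \ref{T:local}}
It remains to prove Part \eqref{local:2}. Fix $Q^0$ with no root in $\Sigma$, and choose $D$ and $B$ as in Section \ref{ssec:family}, with $\deg D$ large. We must compare the generalized eigenspace of $V_\beta$ at $Q^0$ with the local ring of $Z_\beta$.

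The modules $\bV^c$ of Lemma \ref{L:Verma}, with highest weights $\psi^c$ and $D_i=D$, have the same underlying $Y^-$-module. They are the fibers of a module over $Y\otimes\mcO(B)$, whose weight spaces are free of finite rank over $\mcO(B)$. The constructions of Lemma \ref{L:bimod} and Proposition \ref{P:trace} are $\mcO(B)$-linear. So they produce a module over $\mcO(B)\otimes\mcO_\beta$ which is free of finite rank over $\mcO(B)$, with fibers $H(\bV^c,\kappa)_\beta$.

Let $\mcH$ be the associated coherent analytic sheaf on $B\times\mcC_\beta$. Each stalk of $\mcH$ is a direct summand of a finite free module over the corresponding local ring of $B$. Hence every nonzero stalk is Cohen--Macaulay of dimension $\dim B$. By Proposition \ref{P:loc}, the generalized eigenspace of $V_\beta$ at $Q^0$ is the stalk at $Q^0$ of the restriction of $\mcH$ to $\{c^0\}\times\mcC_\beta$.

We claim that, near $(c^0,Q^0)$, the sheaf $\mcH$ is an $\mcO_\mcZ$-module. Let $(c,Q)$ be a nearby point, and consider the generalized eigenspace of $\bV^c_\beta$ at $Q$. By Proposition \ref{P:poles}, $n_j/q_j=e_jt_j$ is regular on this space at the zeros of $q_j$. It is therefore a polynomial in $s$, so the equations of $\mcZ$ act by zero. Thus these equations act by zero on each fiber over $B$. Since $\mcH$ is free over the reduced space $B$, they act by zero on $\mcH$, which proves the claim.

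In particular, $Q^0$ is not an eigenvalue if $Q^0\notin Z_\beta$. Suppose now that $Q^0\in Z_\beta$. By Theorem \ref{T:smooth}, $\mcZ$ is smooth near $(c^0,Q^0)$, and separated points of $\mcZ$ accumulate at this point. Being separated is an open condition. By Lemma \ref{L:sep} and Proposition \ref{P:adm}, the fiber of $\mcH$ at each separated point of $\mcZ$ is one-dimensional.

It follows that $\mcH$ is nonzero at $(c^0,Q^0)$ and that $\dim\mcZ=\dim B$ there. So the stalk of $\mcH$ is a maximal Cohen--Macaulay module over the regular local ring of $\mcZ$. It is free by the Auslander--Buchsbaum formula, and the separated points show that its rank is one.

Restricting to the fiber over $c^0$, we find that the generalized eigenspace at $Q^0$ is free of rank one over the local ring of $Z_\beta$. This ring is therefore Artinian. It is the quotient of a regular local ring of dimension $\dim B$ by $\dim B$ elements, so it is a complete intersection. Finally, $Z_\beta$ is finite because $V_\beta$ is finite-dimensional. \qed

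\subsection{Generic twists}
To exclude roots in $\Sigma$, we compare the limits $\kappa_i\to0$ and $\kappa_i\to\infty$.

\begin{proposition}\label{P:generic}
Let $V=L(m)$ be finite-dimensional. Fix a congruence class which meets the spectral parameters of the factors $\sY_{j,n}$ of $m$. Let $z_-$ and $z_+$ be the least and the greatest of these parameters in the class. If $a\leq z_-$ or $a\geq z_+$, then $\det\mcQ_i(a)$, computed on $V_\beta$, is not identically zero as a function of $\kappa$.
\end{proposition}

\begin{proof}
The module $V$ is a subquotient of the tensor product of the fundamental modules indexed by the factors of $m$.

When the $\kappa_i$ vanish, the eigenvalues of $\mcQ$ are the $Q$ for which $m\sA_Q^{-1}$ is an $\ell$-weight of $V$. By \ref{Q1}, such an $\sA_Q$ involves no $\sY_{j,n}$ with $n<z_-$. By \ref{E}, every root of $Q$ in the class is greater than $z_-$. This settles the case $a\leq z_-$.

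For the other case, put
\[
R'=\C[\kappa_i^{-1}]_{i\in\mbI}\big[(1-\kappa^{-\alpha})^{-1}\big]_{\alpha>0}.
\]
Let $H'$ be the quotient of $N\otimes R'$ by the elements $\kappa^{-\gamma}n\cdot y-y\cdot n$, for $y\in Y^-_\gamma$. The map $V\otimes R'\to H'$ is surjective, by the first half of the proof of Proposition \ref{P:trace}. It is injective because it becomes an isomorphism once the $\kappa_i^{-1}$ are inverted. Hence the $\mcQ_i(u)$ are regular at the point where all the $\kappa_i^{-1}$ vanish. Their values there are given by the action of $Y^0$ on $N/Y^-_{>0}\cdot N\cong V$.

Let $S$ be the antipode. The map $N\to V$ given by $y\otimes v\mapsto S(y)v$ kills $Y^-_{>0}\cdot N$ and is the identity on $V$. So it realizes the last isomorphism. For $p\in\mfp$, write
\[
\Delta(p)=p\otimes1+1\otimes p+\sum y'\otimes y''
\]
as in Lemma \ref{L:cop}. Then $p$ acts on $N/Y^-_{>0}\cdot N\cong V$ by
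\[
p+\sum S(y')y''=-S(p).
\]
This is the transpose of the action of $-p$ on the dual module $V^*$. The limiting eigenvalues $Q$ therefore satisfy $\sA_Q=m\,m^*$, where $m^*$ is an $\ell$-weight of $V^*$.

The dual of $W_j(n)$ is a fundamental module. By the case $\beta=0$ of the previous paragraph, its monomial of lowest weight is $\sY_{j,n}^{-1}$. By \ref{Q1}, its monomials involve only variables $\sY_{l,n'}$ with $n'\leq n$. So $m\,m^*$ involves no $\sY_{l,n'}$ with $n'>z_+$. By \ref{E}, every root of $Q$ in the class is less than $z_+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Lemma \ref{L:KR}, $V$ is irreducible. The set $\Sigma$ is the union of the classes of the $a_k$, and $z_-=z_+$ in each class. By Proposition \ref{P:generic}, the equation $\det\mcQ_i(a)=0$ defines a proper closed subset of the regular part of $\bT$, for each $a\in\Sigma$, each $i$ and each $\beta$.

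These subsets form a locally finite family, because $\Sigma$ is discrete and the roots of $\det\mcQ_i(u)$ depend continuously on $\kappa$. Outside their union, $V_\beta=V_\beta^\circ$ for all $\beta$.

The remaining assertions follow from Theorem \ref{T:local}. The Bethe algebra separates the weight spaces, by Corollary \ref{C:gen} with $n=0$. The eigenspaces are lines because a local Artinian complete intersection has a one-dimensional socle.
\end{proof}

\subsection{Kirillov--Reshetikhin chains}
If one does not ask for explicit equations, the condition that $Q$ have no root in $\Sigma$ can be weakened.

\begin{proposition}\label{P:narrow}
Let $V=L(\psi)$ and let $\kappa$ be regular. Suppose that, for each $i$, the function $\psi_i$ has neither a zero nor a pole at any root of $Q^0_i$. Then the generalized eigenspace of $\mcQ$ at $Q^0$ is either zero or the regular representation of a local complete intersection.
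\end{proposition}

\begin{proof}
Let $\mfm$ be the maximal ideal of $Q^0$, and localize at $\mfm$. Apply Proposition \ref{P:loc} with $D_i$ equal to the denominator of $\psi_i$. It shows that the generalized eigenspace is the cokernel of $\partial_\psi$. Choose $k$ such that $\mfm^k$ kills this cokernel.

There is a rational highest weight $\psi'$, with no zero or pole congruent to a root of $Q^0$, such that
\[
\psi'_i\equiv\psi_i\pmod{(Q_i^0)^{k+1}}\quad\text{for all }i.
\]
Indeed, fix a denominator of large degree with no root in these classes. The monic numerators satisfying the congruence form an affine space, in which we need only avoid countably many hyperplanes.

In $\mcO_{\beta-\alpha_i}[z]$ we have $Q_i(z)=0$, so $Q^0_i(z)$ lies in the ideal generated by $\mfm$. Hence $\partial_{\psi'}-\partial_\psi$ takes values in $\mfm^{k+1}Y^-_\beta$. By Nakayama's lemma, the two maps have the same image. We conclude by applying Theorem \ref{T:local} to $L(\psi')$.
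\end{proof}

\begin{proof}[Proof of Theorem \ref{T:KR}]
Let $z_-\leq z_+$ be the endpoints of the Kirillov--Reshetikhin module, and let $i$ be its node. By Lemma \ref{L:KR}, $V$ is irreducible. The only zero of its highest weight is at $z_--d_i$, and the only pole is at $z_++d_i$.

By Proposition \ref{P:generic}, for generic $\kappa$ no eigenvalue of $\mcQ_i$ vanishes at either point. So Proposition \ref{P:narrow} applies to every eigenvalue, and Corollary \ref{C:gen} completes the proof.
\end{proof}

\end{document}
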